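\documentclass[envcountsame,envcountsect]{svmult}
\usepackage{amsmath,amssymb,enumerate}
\smartqed
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\res}{\mathop{\rm res}\nolimits}
\newcommand{\ord}{\mathop{\rm ord}\nolimits}

\begin{document}

\title*{Most curves of bounded conductor are hyperelliptic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\abstract{We count all curves of genus $g\geq 3$ over $\QQ$ by conductor.
Using Vojta's inequality, whose proof has recently been announced, we show that
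100\% of them are hyperelliptic, with a power saving. For $g\geq 4$ we determine
the exponent of growth up to an error of $1/(8g^2-2)$. The main step is an
unconditional positivity theorem for subvarieties of the moduli space of stable
curves.}

\section{Introduction}

Let $Y$ be a smooth, projective, geometrically connected curve of genus
$g\geq 3$ over $\QQ$. Its conductor
\[
   N_Y=\prod_p p^{f_p(Y)}
\]
is the conductor of its Jacobian. By Faltings' theorem \cite{Faltings}, only
finitely many $\QQ$-isomorphism classes of such curves satisfy $N_Y\leq X$. We
ask how many there are, and what a typical one looks like.

B\"orner, Bouw and Wewers \cite{BBW} studied the problem of finding all Picard
curves of bounded conductor; see also \cite{BKSW}. They isolated a basic
obstacle, the \emph{exceptional primes}, at which $Y$ has bad reduction although
$f_p=0$. For general curves there is a second obstacle: in large genus they
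cannot be parametrized by equations with free coefficients.

For elliptic curves the predicted order of growth is $X^{5/6}$
(\cite{Watkins}). Shankar, Shankar and Wang \cite{SSW} established it for certain
large families, and Vojta's inequality is applied to the problem in \cite{Ell}.
Our main result concerns all curves of a given genus, with no condition on their
equations or their reduction. Put
\[
   \alpha_g:=\frac{2g+3}{4g+2}=\frac12+\frac1{2g+1}.
\]

\begin{theorem}\label{thm:main}
Let $g\geq 3$ and $\epsilon>0$. Consider the isomorphism classes of curves of
genus $g$ over $\QQ$ with conductor at most $X$, as $X\to\infty$. In (b) and (c)
we take Vojta's inequality (Theorem \ref{thm:vojta}) as given.
\begin{enumerate}[(a)]
\item The number of hyperelliptic classes is $\gg X^{\alpha_g}$.
\item There is a constant $\beta_g<\alpha_g$, depending only on $g$, such that
the number of nonhyperelliptic classes is $O(X^{\beta_g+\epsilon})$. In
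particular, the proportion of hyperelliptic curves tends to $1$. One may take
$\beta_3=19/30$.
\item If $g\geq 4$, the total number is $O(X^{\alpha_g+1/(8g^2-2)+\epsilon})$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:vojta} was conjectured in \cite{Vojta}. A proof with a Lean
formalization was announced in December 2026 (\cite{OAI}; see \cite{Manin},
Appendix A). We use it as a black box and have not checked that proof.

Vojta's inequality has an unspecified exceptional set. To count with it, one
needs information about \emph{every} subvariety of the moduli space. This is
supplied by the following result, which does not depend on Vojta's inequality.
The \emph{toric rank} of a stable curve is the first Betti number of its dual
graph.

\begin{theorem}\label{thm:intro}
Let $Z$ be a smooth complex projective variety with a generically finite map to
$\Mb_g$, $g\geq 3$. Assume that the general curve is smooth and
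nonhyperelliptic, and that the singular curves lie over a simple normal
crossings divisor. Let $D_1$ (resp.\ $D_2$) be the sum of its components with
generic toric rank $1$ (resp.\ at least $2$). Then
\[
    K_Z+\beta_g D_1+\tfrac34 D_2
\]
is pseudo-effective.
\end{theorem}

Theorem \ref{thm:geo} is a more general version. By Viehweg--Zuo \cite{VZ} and
Campana--P\u{a}un \cite{CP}, $K_Z$ becomes big when the entire boundary is added
with coefficient $1$. For us the coefficients are the point. The coefficient of
$D_1$ becomes the exponent in Theorem \ref{thm:main}, and the coefficient $0$
along the divisors of compact type takes care of the exceptional primes.

Sections \ref{sec:fano} and \ref{sec:fibers} contain the geometry. We apply
Bogomolov's inequality to the cotangent bundle of the total space of a family.
This combines ideas from Miyaoka's orbifold inequality \cite{Miyaoka}, Simpson's
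proof of the Miyaoka--Yau inequality \cite{Simpson}, and Moriwaki's use of
fiberwise semistability \cite{Moriwaki}. In Section \ref{sec:count} we turn
Vojta's inequality into a counting principle. As in \cite{Ell}, it is applied on
a blow-up of a large product. Section \ref{sec:Q} finishes the proof of Theorem
\ref{thm:main}.

\section{Stable curves over a log Fano base}\label{sec:fano}

\subsection{Setup and notation}\label{setup}

In Sections \ref{sec:fano} and \ref{sec:fibers} we work over $\CC$ and write
$k:=2g-2$. For a rational number $\beta\in[1/2,3/4]$ put
\[
    a(0):=1,\qquad a(1):=1-\beta,\qquad a(t):=1/4\quad (t\geq 2).
\]
Let $\cW$ be a smooth, proper, connected Deligne--Mumford stack with projective
coarse space. Let $\cW\to\Mb_g^M$ be generically finite onto its image, where
$M\geq 1$. Let $D\subset\cW$ be a simple normal crossings divisor outside which
all $M$ curves are smooth. For a component $E$ of $D$, let $t(E)$ be the sum of
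the $M$ toric ranks at its generic point. Define
\begin{equation}\label{eq:Delta}
    \Delta:=\sum_E\big(1-a(t(E))\big)E.
\end{equation}

\begin{theorem}\label{thm:geo}
For each $g\geq 3$ there is a rational number $\beta_g\in[1/2,\alpha_g)$, with
$\beta_3=19/30$, such that $K_\cW+\Delta$ is pseudo-effective in each of the
following cases.
\begin{enumerate}[(a)]
\item All $M$ generic curves are nonhyperelliptic, and $\beta=\beta_g$.
\item We have $g\geq 4$ and $\beta=\alpha_g+1/(8g^2-2)$.
\end{enumerate}
\end{theorem}

Until the end of Section \ref{sec:fibers} we assume that $K_\cW+\Delta$ is not
pseudo-effective, and seek a contradiction. Fix a rational
$\epsilon\in(0,1/4)$ such that $K_\cW+\Delta+\epsilon D$ is not pseudo-effective
either.

\subsection{Reduction to a surface}

The divisor $K_\cW+\Delta+\epsilon D$ is the pullback of $K_W+\Delta_W$, where
$W$ is the coarse space and $(W,\Delta_W)$ is a $\QQ$-factorial klt pair. By
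\cite{BCHM}, Corollary 1.3.3, a minimal model program for this pair ends with a
Mori fiber space. Its general fiber $(Z,\Delta_Z)$ is klt, and
$-(K_Z+\Delta_Z)$ is ample. Choose a general effective $\QQ$-divisor $\Gamma$
such that $(Z,\Delta_Z+\Gamma)$ is klt and $K_Z+\Delta_Z+\Gamma\sim_\QQ 0$. Let
$B_0\subset Z$ be a general complete intersection curve of high degree.

Near a general point of a boundary component $z_1=0$ with coefficient $\delta$,
the orbifold cotangent bundle is generated by $z_1^{-\delta}dz_1,dz_2,\ldots$.
It is defined on a suitable ramified cover. The theorem of Campana--P\u{a}un
(\cite{CP}, Theorem 2.1) says that, for a log canonical pair with
pseudo-effective log canonical class, it is nef on the preimage of a general
complete intersection curve. For $(Z,\Delta_Z+\Gamma)$ it also has degree $0$.
It is therefore semistable of degree $0$, and remains so on every further cover
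of $B_0$.

The minimal model program extracts no divisors. Hence a neighborhood of $B_0$ in
$Z$ is a locally closed subvariety of $W$. Let $\cB\subset\cZ\subset\cW$ be the
preimages of $B_0$ and of this neighborhood. They are smooth, and $\cB$ meets $D$
transversally in general points. At least one of the $M$ families is
nonisotrivial on $\cB$. We fix one and denote it by $\cX\to\cZ$. Logarithmic
differentials will have poles along its singular fibers.

Choose a finite cover $B\to\cB$ by a smooth projective curve. We take its
ramification indices $e_b$ at the singular fibers, and at the other boundary
points, to be sufficiently divisible. Let $f:S\to B$ be the resulting stable
curve and $\omega$ its relative dualizing sheaf. Then $\omega$ is nef and
\[
    \kappa:=\omega^2>0.
\]
From now on $b$ runs over the points with singular fiber $S_b$. We write $c_b$
for the number of nodes, $t_b$ for the toric rank, and $a_b:=a(t_b)$. We call
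$b$ \emph{simple} if $c_b=t_b=1$.

\'Etale locally, a node of $\cX$ has an equation $xy=u^m$, where $u$ is a local
equation of $D$ and $m\geq 1$. We regard $S$ as a smooth orbifold, with charts
\[
    x=\xi^{e_bm},\qquad y=\eta^{e_bm},\qquad u=(\xi\eta)^{e_b}
\]
of degree $e_bm$ at the nodes.

The extension
$0\to f^*\Omega_\cZ(\log)|_B\to\Omega_\cX(\log)|_S\to\omega\to 0$
is classified by the dual Kodaira--Spencer map
$f_*\omega^{\otimes 2}\to\Omega_\cZ(\log)|_B$. Let $Q\neq 0$ be the saturation of
the image of this map. The extension comes from a unique subbundle
$\cE\subset\Omega_\cX(\log)|_S$ with
\begin{equation}\label{eq:ext}
    0\to f^*Q\to\cE\to\omega\to 0 .
\end{equation}
In particular $2\,{\rm ch}_2(\cE)=\kappa$.

For each component $C_v$ of $S_b$, the coefficient of $du/u$, taken modulo $u$,
defines a residue map $\res_v$ on $\cE$. At a node there is one residue for each
branch. The two residues agree on $f^*Q$, and they differ by $m$ on a lift of
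$dx/x$.

The residue does not vanish on the fiber of $Q$ at $b$. Otherwise every $\res_v$
would induce a map from $\omega$ to $\OO$ on the normalization of $C_v$. These
maps vanish because $\omega\cdot C_v>0$, which contradicts the previous
paragraph. Thus \emph{the two residues at a node are linearly independent on
$\cE$}.

Let $U\subset Q$ be the subsheaf of sections whose residue at each $b$ vanishes
to order $e_b(a_b-\epsilon)$. Since $a(t)$ is nonincreasing, $U$ is contained in
the orbifold cotangent bundle considered above. Consequently
\begin{equation}\label{eq:nef}
    U^\vee\ \text{is nef.}
\end{equation}

\subsection{The filtration on the generic fiber}

Let $C$ be the geometric generic fiber of $f$ and $V:=\cE|_C$. There is an exact
sequence
\[
    0\to\OO_C^{\,n}\to V\to\omega_C\to 0,\qquad 1\leq n\leq 3g-3,
\]
and $H^0(V^\vee)=0$ by the definition of $Q$. The map $V\to\omega_C$ makes
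$V\oplus\OO_C$ a Higgs bundle of rank $r:=n+2$ and degree $k$.

Its Harder--Narasimhan filtration is unique, so it respects the direct sum. The
first step has positive degree, so its $V$-part is not contained in
$\OO_C^{\,n}$. The steps therefore have the form $V_j\oplus\OO_C$, with
\[
    V_1\subset\cdots\subset V_J=V
\]
and $V_1\to\omega_C$ nonzero. Let $r_j$, $d_j$ and $\mu_j=d_j/r_j$ be the rank,
degree and slope of the $j$th graded piece. If $r_1=2$, then $J\geq 2$, and
\emph{we redefine $\mu_1:=\mu_2$}. Set $\mu_{J+1}:=0$ and
\[
    A:=1-\frac{2\mu_1}{k}+\frac1{k^2}\sum_j\mu_jd_j.
\]

\begin{lemma}\label{lem:HN}
\begin{enumerate}[(a)]
\item If $J\geq 2$, then $\mu_J\geq 1$.
\item If $1\leq j<J$ and $\mu_{j+1}<2$, then $V_j\cap\OO_C^{\,n}$ is spanned by
constant vectors.
\item We have $2/3\leq A<1$, and $A=2/3$ only if $J=1$ and $r=3$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $1\leq j<J$ put $G:=V/V_j$. Then $H^0(G^\vee)=0$, $\deg G<k$, and
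$\OO_C^{\,n}\to G$ is generically surjective.

(a) Let $\rho$ be the rank of $G$. A choice of $\rho$ generically independent
sections embeds $G^\vee$ into $\OO_C^{\,\rho}$ with colength $\deg G$. Taking
global sections gives $\rho\leq\deg G$. Apply this with $j=J-1$.

(b) The image of $\OO_C^{\,n}$ in $G$ is the direct sum of a trivial bundle and a
globally generated bundle $G'$ with $H^0(G'^\vee)=0$. Suppose that $G'$ has rank
$\rho>0$. It is generated by $\rho+1$ sections, which gives an exact sequence
\[
    0\to G'^\vee\to\OO_C^{\,\rho+1}\to\det G'\to 0.
\]
So $h^0(\det G')\geq\rho+1$. As $\deg G'<k$, Clifford's theorem gives
$\deg G'\geq 2\rho$. This contradicts $\mu_{j+1}<2$. Hence the image is trivial,
and (b) follows.

(c) All $d_j$ are positive, so $\sum\mu_jd_j\leq k\mu_1$ and $A<1$. If
$r_1\geq 3$, then $\mu_1d_1\geq 3\mu_1^2$. If $r_1=2$, then $d_1>2\mu_2$ and
$d_2\geq\mu_2$, so $\mu_1d_1+\mu_2d_2>3\mu_1^2$. Thus
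$A\geq 1-2\mu_1/k+3(\mu_1/k)^2\geq 2/3$, and equality forces $J=1$ and $r=3$.
\qed
\end{proof}

Let $\cV_j\subset\cE$ be the saturated subsheaf extending $V_j$. By uniqueness it
descends to the family over $\cB$, where $u$ is a uniformizer along each
component of a singular fiber. So at the generic point of $C_v$ the restriction
of $\res_v$ to $\cV_j$ is either zero or surjective. Let $j(v)$ be the least $j$
for which it is surjective, and put
\[
    \mu(b):=\frac1k\sum_{C_v\subset S_b}\mu_{j(v)}\,(\omega\cdot C_v)>0.
\]
In codimension one, the image of $\cV_j$ in $\omega$ is $\omega(-R_j)$, for
effective divisors $R_1\geq\cdots\geq R_J=0$.

\subsection{The basic inequality}

\begin{proposition}\label{prop:basic}
For any choice of rational numbers $a'_b\in[0,1]$ we have
\begin{equation}\label{eq:basic}
 A\kappa+\frac2k\sum_j(\mu_j-\mu_{j+1})\,\omega\cdot R_j
 +2\sum_b e_b\Big(\mu(b)(a'_b-a_b+\epsilon)-c_b{a'_b}^2\Big)\leq 0.
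\end{equation}
\end{proposition}

\begin{proof}
Enlarging the cover $B$ multiplies all terms by the same degree, so we may assume
that $l_b:=e_ba'_b$ is an integer. Let $\cE'\subset\cE$ consist of the sections
whose residue along each branch of $S_b$ vanishes to order $l_b$. Since the two
residues at a node are independent, $\cE'$ is locally free and there is an exact
sequence
\[
  0\to\bigoplus_b\OO_{l_bS_b}\to\cE/\cE'\to
  \bigoplus_{\text{nodes}}\OO/(\xi^{l_b},\eta^{l_b})\to 0.
\]
A node contributes the orbifold length $l_b^2/(e_bm)\leq e_b{a'_b}^2$. Hence
\begin{equation}\label{eq:ch}
   2\,{\rm ch}_2(\cE')\geq\kappa-2\sum_be_bc_b{a'_b}^2.
\end{equation}
Put $\cV'_j:=\cV_j\cap\cE'$, and let $\cG_j$ be the graded pieces of the
filtration of $\cE'\oplus\OO$ by the $\cV'_j\oplus\OO$.

\medskip\noindent
{\bf Claim 1}: We have $2\,{\rm ch}_2(\cG_j)\leq c_1(\cG_j)^2/r_j$.

Passing to the reflexive hull can only increase ${\rm ch}_2$. We then pull back
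to a smooth projective surface $S'$ which is generically finite over the orbifold
$S$, and on which the singular fibers have simple normal crossings support.
Pullback of differentials gives $\cG_1$ a logarithmic Higgs field. The other
pieces get the zero Higgs field. Each piece is semistable on the components of a
general fiber $F$, since semistability is preserved by finite covers of curves.

Fix an ample class $H$ and let $L=H+NF$. The $L$-slopes of the
Harder--Narasimhan factors of the Higgs bundle $\cG_j$ differ from the $L$-slope
of $\cG_j$ by an amount bounded independently of $N$. Each factor satisfies
Bogomolov's inequality $2\,{\rm ch}_2\leq c_1^2/{\rm rank}$ for semistable
logarithmic Higgs sheaves (\cite{Simpson}; \cite{Mochizuki}, Theorem 6.5; see
also \cite{Langer}). The Hodge index theorem now gives
$2\,{\rm ch}_2(\cG_j)-c_1(\cG_j)^2/r_j\leq O(1/L^2)$. Letting $N\to\infty$ proves
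the claim.

\medskip
Put $w_j:=c_1(\cV'_j)\cdot\omega$ and $w_0:=0$. The class
$c_1(\cG_j)-(d_j/k)\omega$ has degree zero on the fibers, so its square is at
most zero. Therefore
\begin{equation}\label{eq:piece}
   2\,{\rm ch}_2(\cG_j)\leq\frac{\mu_j}{k}
   \Big(2(w_j-w_{j-1})-\frac{d_j}{k}\kappa\Big).
\end{equation}
If $r_1=2$, this is first obtained with the original $\mu_1$. In that case
$\cV'_1$ is a line bundle and Claim 1 reads $c_1(\cG_1)^2\leq c_1(\cG_1)^2/2$.
So ${\rm ch}_2(\cG_1)\leq 0$, and \eqref{eq:piece} stays true when $\mu_1$ is
lowered to $\mu_2$.

\medskip\noindent
{\bf Claim 2}: We have
\[
   w_j\leq\kappa-\omega\cdot R_j-\sum_b e_b(a'_b-a_b+\epsilon)
   \sum_{C_v\subset S_b,\ j(v)\leq j}\omega\cdot C_v.
\]

Let $\cK:=\cV_j\cap f^*Q$, so that $c_1(\cV_j)=c_1(\cK)+\omega-R_j$. By
\eqref{eq:nef} and the nefness of $\omega$, we have
$c_1(\cK\cap f^*U)\cdot\omega\leq 0$. Along $C_v$, the colength of
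$\cK\cap f^*U$ in $\cK$ is zero if $j(v)>j$, and at most $e_b(a_b-\epsilon)$
otherwise. The colength of $\cV'_j$ in $\cV_j$ is zero if $j(v)>j$, and exactly
$e_ba'_b$ otherwise. The claim follows.

\medskip
Summing \eqref{eq:piece} gives
\[
  2\,{\rm ch}_2(\cE')\leq\frac2k\sum_j(\mu_j-\mu_{j+1})w_j
   -\frac{\kappa}{k^2}\sum_j\mu_jd_j.
\]
Insert \eqref{eq:ch} and Claim 2 to obtain \eqref{eq:basic}.
\qed
\end{proof}

The next lemma compensates for the loss caused by an unstable generic fiber.

\begin{lemma}\label{lem:node}
For every $j$ we have $\omega\cdot R_j\geq\frac{g-1}{2g}\sum e_b$, where the sum
runs over the simple fibers $S_b=C_v$ with $\mu(b)<2$ and $j(v)>j$.
\end{lemma}

\begin{proof}
We first show that $R_j$ passes through the node of such a fiber. It suffices to
treat $j=j(v)-1$. By Lemma \ref{lem:HN}(b), $\cV_j\cap f^*Q=f^*Q'$ for a
subbundle $Q'\subset Q$. If $R_j$ missed the node, the map
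$\cV_j/f^*Q'\to\omega$ would be an isomorphism on a punctured neighborhood of it.
The inverse extends across the node, because $\cE/f^*Q'$ is locally free. So
$\cV_j$ would contain a lift of $dx/x$. The two residues of this lift differ,
whereas $\res_v$ vanishes on $\cV_j$. This is a contradiction.

After base change, the horizontal part of $R_j$ is a sum of sections. Let
$\sigma$ be one of them. At a node through which it passes, write
$\ord x(\sigma)=\rho\cdot\ord u$, with $0<\rho<m$. Adjunction on $S$ gives
\[
    \sigma^2=-\omega\cdot\sigma+\sum e_b\,\rho(m-\rho)/m,
\]
summed over these nodes. From $(k\sigma-\omega)^2\leq 0$ and $\kappa\geq 0$ we get
\[
    \omega\cdot\sigma\geq\frac{g-1}{g}\sum e_b\,\rho(m-\rho)/m.
\]
Now $R_j$ descends to the family over $\cB$. A local branch through the node, of
degree $l$ over $\cB$, yields $l$ sections with the same $\rho\in\frac1l\ZZ$.
Here $lm\geq 2$, and $l\rho(m-\rho)/m\geq 1-1/(lm)\geq 1/2$. If there is no
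horizontal branch through the node, then $R_j\geq e_bS_b$, and this fiber
contributes $ke_b$. Adding up proves the lemma.
\qed
\end{proof}

\section{The singular fibers}\label{sec:fibers}

We now bound $\kappa$ from below by a sum of local terms, and show that each
singular fiber can be made to contribute positively to \eqref{eq:basic}.

\subsection{Slope inequalities}

Given a triple $T=(s,s',s'')$, we assign a weight to every node. A separating
node has weight $s''$. If $t_b=1$ and the cycle in the dual graph has at least
two edges, the nodes on this cycle have weight $s'$. All other nodes have weight
$s$. Let $\kappa_b$ be the sum of the weights on $S_b$. We call $T$
\emph{admissible} if
\[
     \kappa\geq\sum_be_b\kappa_b.
\]
Convex combinations of admissible triples are admissible. Put
$s_0:=(g-1)/(2g+1)$.

\begin{lemma}\label{lem:slope}
\begin{enumerate}[(a)]
\item The triple $T_0:=\big(s_0,\frac{4g-7}{2g+1},\frac{10g-13}{2g+1}\big)$ is
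admissible.
\item If $g=3$ and $C$ is nonhyperelliptic, then $(\frac13,1,3)$ is admissible.
\item If $g\geq 4$ and $C$ is nonhyperelliptic, then $T_1:=(s_1,s_1,s_1)$ is
admissible, where
\[
   s_1=\frac25\quad(g=4),\qquad s_1=\frac{10}{23}\quad(g=5),\qquad
   s_1=\frac{6g-5}{12g+5}\quad(g\geq 6).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda:=\deg f_*\omega$. Let $\Gamma_b$ be the dual graph of $S_b$, with
edge lengths $m$. Noether's formula says that $\kappa=12\lambda-\delta$, where
$\delta=\sum e_b\,\ell(\Gamma_b)$ and $\ell$ is the total length.

(a) Zhang's inequality (\cite{Zhang}, \S~1.4) states that
$\lambda\geq\sum e_b\lambda(\Gamma_b)$, for a certain graph invariant
$\lambda(\Gamma)$. Cinkir \cite{Cinkir} proves that
\begin{equation}\label{eq:cinkir}
  \lambda(\Gamma)=\frac{(6g-6)\tau+\theta+(g+1)\ell}{16g+8}
  \ \geq\ \frac{g}{8g+4}\ell_0+\sum_{i\geq 1}\frac{i(g-i)}{2g+1}\ell_i.
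\end{equation}
Here $\ell_0$ is the length of the nonseparating edges and $\ell_i$ that of the
separating edges of type $i$. Moreover, $\tau$ is the tau constant, and
$\theta=\sum_{p,q}K_pK_q\,r(p,q)$, where $K$ is the canonical divisor of the
graph and $r$ the resistance. The inequality gives the weights $s$ and $s''$.

If $\Gamma$ has exactly one cycle, then $\tau=\ell_0/12+(\ell-\ell_0)/4$. The
difference of the two sides of the inequality in \eqref{eq:cinkir} is then
\[
    \frac{1}{4g+2}\sum_{p\neq q}g_pg_q\,r(p,q).
\]
The sum runs over ordered pairs of vertices on the cycle, and $g_p\geq 1$ is the
genus of the component $p$ together with the trees attached to it. We have
$\sum g_p=g-1$ and $r(p,q)\geq 1/2$. For a cycle with $c\geq 2$ edges the sum is
therefore at least $c(g-2)/2$. Each of its nodes gains the weight
$3(g-2)/(2g+1)$, which gives $s'$.

(b) The hyperelliptic divisor on $\Mb_3$ has class
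$h=9\lambda-\delta_0-3\delta_1$ (\cite{HM}). Hence
$\kappa=\frac13\delta_0+3\delta_1+\frac43h$. A fiber with nodes of weight $s'$
has exactly two of them. It is a union of two curves of arithmetic genus $1$
meeting twice, so it lies on the hyperelliptic divisor and contributes at least
$e_b$ to $h$.

(c) An inequality $\kappa\geq\sigma\lambda$ is equivalent to
$\kappa\geq\frac{\sigma}{12-\sigma}\delta$. Konno \cite{Konno} proves it with
$\sigma=24/7$ for $g=4$ and $\sigma=40/11$ for $g=5$. For $g\geq 6$ we prove it
with $\sigma=4-10/(3g)$, by the methods of Xiao \cite{Xiao} and Konno.

Let $m_1\geq\cdots\geq m_g\geq m_{g+1}:=0$ be the Harder--Narasimhan slopes of
$f_*\omega$, repeated according to rank. Put $x_i:=m_i-m_{i+1}$, so that
$\lambda=\sum ix_i$. Xiao's lemma states that
$\kappa\geq\sum(d+d^+)(\nu-\nu^+)$, summed over any subsequence of the steps of
the filtration. Here $\nu$ is the minimal slope of a step and $d$ is the degree
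of the moving part of its linear system on $C$. The superscript refers to the
next step of the subsequence, with $(d^+,\nu^+)=(k,0)$ at the end.

By Clifford's theorem, a step of rank $i$ with $2\leq i<g$ has $d\geq 2i-1$.
Using all steps, or only the first and the last, we get
\begin{align}
 \kappa&\geq 3x_1+\sum_{i=2}^{g-2}4i\,x_i+(4g-5)x_{g-1}+(4g-4)x_g,\label{eq:X1}\\
 \kappa&\geq k(x_1+\cdots+x_{g-1})+(4g-4)x_g.\label{eq:X2}
\end{align}
Next, filter $f_*\omega^{\otimes2}$ by the squares of the steps and the products
of consecutive steps. A product of steps of ranks $i,i'$ has rank at least
$i+i'-1$ and minimal slope at least $m_i+m_{i'}$. The last square has rank $3g-3$
by Max Noether's theorem. Since $\deg f_*\omega^{\otimes 2}=\kappa+\lambda$, we
obtain
\begin{equation}\label{eq:X3}
 \kappa\geq\sum_{i<g}(3i-1)x_i+(5g-6)x_g.
\end{equation}
Combine \eqref{eq:X1}, \eqref{eq:X2}, \eqref{eq:X3} with weights $1-p-q,\,p,\,q$,
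where $p=1/k$ and $q=2/(3g-6)$. The coefficient of $x_i$ is $4i$ minus the
following quantity:
\[
\begin{array}{c|c|c|c}
 i=1&2\leq i\leq g-2&i=g-1&i=g\\ \hline
 \ 3p+q\ &\ 4ip-1+(i+1)q\ &\ 2-p+(g-1)q\ &\ 10/3
\end{array}
\]
For $g\geq 6$ each entry is at most $10i/(3g)$. This proves (c).
\qed
\end{proof}

\subsection{Proof of Theorem \ref{thm:geo}}

Let $T$ be admissible with $s\geq s_0$. Define
\[
   G_b:=A\kappa_b+2\mu(b)(a'_b-a_b)-2c_b{a'_b}^2+\gamma_b,
\]
where $\gamma_b:=\frac2k(\mu_1-\mu(b))\frac{g-1}{2g}$ if $b$ is simple and
$\mu(b)<2$, and $\gamma_b:=0$ otherwise. Since $A\kappa>0$, Proposition
\ref{prop:basic} shows that there is a singular fiber. Together with Lemma
\ref{lem:node} it then gives $\sum e_bG_b<0$. \emph{It therefore suffices to
choose $T$ and the $a'_b$ so that all $G_b\geq 0$.}

\begin{lemma}\label{lem:nonsimple}
Assume one of the following conditions.
\begin{enumerate}[(i)]
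\item $s'\geq 3/4$ and $As''\geq 2$.
\item $J=1$, $r>k$, $s'\geq 1/2$ and $s''\geq 2$.
\end{enumerate}
Then for each $b$ that is not simple there is a choice of $a'_b$ with $G_b\geq 0$.
\end{lemma}

\begin{proof}
For $a'_b=a_b$ we have $G_b=A\kappa_b-2c_ba_b^2$. If $t_b\geq 2$, this is at
least $(\frac23\cdot\frac27-\frac18)c_b>0$.

Assume (i). The same choice works for $t_b=0$. If $t_b=1$, then either the cycle
has at least two edges, or all nodes but one are separating. As $s''\geq 2$ and
$c_b\geq 2$, both cases give $\kappa_b\geq\frac34c_b$. This suffices because
$A\geq 2/3$ and $a_b\leq 1/2$.

Assume (ii) and $t_b\leq 1$. Then $A=1-1/r\geq k/r=\mu(b)$ and
$\kappa_b\geq 2a_b$. So $a'_b=0$ works.
\qed
\end{proof}

Now let $b$ be simple and $\mu:=\mu(b)$. If $\mu\geq 2$, we take $a'_b=1$ and get
$G_b\geq 2\mu\beta-2\geq 0$. If $\mu<2$, we take $a'_b=\mu/2$. There are two
possibilities.

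If $J\geq 2$, then $\mu\geq 1$ and $\sum\mu_jd_j\geq k$ by Lemma
\ref{lem:HN}(a). Provided that $s\leq\frac{g-1}{2g}$, we find
\begin{align}
 G_b&\geq s\Big(1-\frac{2\mu-1}{k}\Big)+\frac{\mu^2}{2}-2\mu(1-\beta)\notag\\
 &=\frac{(\mu-1)^2}{2}+\frac{\mu-1}{2g+1}
   +(s-s_0)\Big(1-\frac{2\mu-1}{k}\Big)-2\mu(\alpha_g-\beta).\label{eq:G1}
\end{align}
The coefficient of $s-s_0$ is at least $1/4$.

If $J=1$, then $\mu=k/r$ and $A=1-1/r$, so
\begin{align}
 \frac{r}{2k}G_b&=\frac{s(r-1)}{2k}+\frac{k}{4r}-(1-\beta)\notag\\
 &=\frac{(r-2g+2)(r-2g-1)}{4(2g+1)r}+(s-s_0)\frac{r-1}{2k}-(\alpha_g-\beta).
 \label{eq:G2}
\end{align}
The first term on the last line is negative only for $r\in\{2g-1,2g\}$, and it is
always at least $-1/(8g^2-2)$.

Part (b) of the theorem now follows by taking $T=T_0$, which satisfies (i) for
$g\geq 4$.

For Part (a) with $g=3$, take $T=(\frac13,1,3)$ and $\beta=19/30$. Condition (i)
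holds. The two expressions above become
\[
   \frac{\mu^2}{2}-\frac{9\mu}{10}+\frac5{12}
   \qquad\text{and}\qquad \frac{r-1}{24}+\frac1r-\frac{11}{30}.
\]
The first is positive. The second is nonnegative for all positive integers $r$,
with equality at $r=5$.

Finally, consider Part (a) with $g\geq 4$. For fixed $g$ there are only finitely
many possible sequences $(r_j,d_j)$. It is enough to show for each of them that
all $\beta<\alpha_g$ sufficiently close to $\alpha_g$ work. Write
$T_x:=(1-x)T_0+xT_1$, and note that $s_1>s_0$.

\medskip\noindent
{\bf Case 1}: $J=1$ and $r\in\{2g-1,2g\}$.\\
Take $T=T_{1/3}$ for $g=4,5$, and $T=T_{1/2}$ for $g\geq 6$. Condition (ii)
holds. For $g\geq 6$ this uses $2s''\geq(11g-14)/(2g+1)\geq 4$. The values of
$s-s_0$ are
\[
    \frac1{45},\qquad\frac{6}{253},\qquad\frac{3g}{2(12g+5)(2g+1)},
\]
respectively. Each exceeds $1/(4g^2-1)$. Since $(r-1)/(2k)\geq 1/2$, the
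expression \eqref{eq:G2} is positive at $\beta=\alpha_g$, and hence nearby.

\medskip\noindent
{\bf Case 2}: $J=1$ and $r=3$.\\
Here $\mu(b)=k/3\geq 2$ for all $b$, so $T_0$ works for every $\beta\geq 1/2$.

\medskip\noindent
{\bf Case 3}: all other sequences.\\
Now $A>2/3$. For small $x>0$, the triple $T_x$ satisfies (i) and
$s_0<s\leq\frac{g-1}{2g}$. At $\beta=\alpha_g$, the relevant expression
\eqref{eq:G1} or \eqref{eq:G2} is bounded below by a positive constant. So we may
lower $\beta$ slightly.

\medskip
This completes the proof of Theorem \ref{thm:geo}. \qed

\section{Counting points with Vojta's inequality}\label{sec:count}

\subsection{The inequality}

Let $W$ be a smooth projective variety over $\QQ$ and $D$ a normal crossings
divisor, and fix an integral model. Heights $h$ are absolute and logarithmic. For
an algebraic point $P\notin D$ with residue field $L$, define
\[
  e(P):=\frac{1}{[L:\QQ]}\Big(\log|{\rm disc}\,L|
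        +\sum_{\mathfrak p}\log N\mathfrak p\Big)-h_{K_W+D}(P),
\]
where $\mathfrak p$ runs over the primes of $L$ at which $P$ meets $D$. We call
the first term the \emph{ramification term}.

\begin{theorem}[Vojta's inequality; \cite{OAI}, Theorem A]\label{thm:vojta}
Let $h$ be an ample height, $d\geq 1$ and $\epsilon>0$. Then
$e(P)\geq-\epsilon h(P)-O(1)$ for all points $P$ of degree at most $d$ outside a
proper closed subset of $W$.
\end{theorem}

We will use the following elementary observation. A prime $p>[L:\QQ]$ is tamely
ramified, so it contributes at most $\log p$ to the ramification term. For points
of bounded degree, any fixed finite set of primes contributes $O(1)$.

\subsection{A counting principle}

Let $W\subset\Aff^N_\QQ$ be an integral closed subvariety. A \emph{cover} of $W$
is a pair $(W',D')$ as above, together with a generically finite surjective
morphism from $W'$ to the closure of $W$ in $(\PP^1)^N$.

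\begin{proposition}\label{prop:count}
Let $H_\nu\to\infty$. Let $A_\nu\subset\QQ^n$ be sets of points whose coordinates
have numerators and denominators bounded by $H_\nu$, with
$\log|A_\nu|\gg\log H_\nu$. Let $\epsilon>0$. Then there are arbitrarily large
$M$ and integral closed subvarieties $W\subset\Aff^{nM}_\QQ$ with the following
property.

For every cover $(W',D')$ of $W$ and every dense open $W^0\subset W$, there are,
for infinitely many $\nu$, a point of $A_\nu^M\cap W^0$ and a preimage $P'\in W'$
of bounded degree such that
\[
     e(P')\geq M\big(\log|A_\nu|-\epsilon\log H_\nu\big).
\]
If hypersurfaces of any bounded degree contain only $o(|A_\nu|)$ points of
$A_\nu$, one can take $W=\Aff^{nM}$.
\end{proposition}

\begin{proof}
We pass to subsequences freely and often omit $\nu$. We may assume that
$\log|A|\geq 2\epsilon\log H$. Fix an integer $l\geq 3/\epsilon$, and choose a
prime $q=q_\nu$ with
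\[
     \log q=l\big(\log|A|-\tfrac{\epsilon}{3}\log H\big)+O(1).
\]
For large $\nu$ we have $2H^2<q\leq H^{3nl}$. In particular, $A^l$ injects into
$\mathbb F_q^{nl}$. Let $m$ be large in terms of $n,l,\epsilon$, and put $M:=lm$.

\medskip\noindent
{\bf Step 1}: the choice of $W$.\\
Choose irreducible $\overline\QQ$-varieties $V_\nu\subset\Aff^n$ of bounded
degree, each containing at least a fixed positive proportion of $A_\nu$. Take
their dimension as small as is possible along a subsequence, and replace $A_\nu$
by $A_\nu\cap V_\nu$. Proper subvarieties of $V_\nu$ of bounded degree then
contain only $o(|A_\nu|)$ points. By induction on $M$, a polynomial of bounded
degree that is nonzero on $V_\nu^M$ vanishes at only $o(|A_\nu|^M)$ points of
$A_\nu^M$.

Let $W$ be a minimal closed subset, defined over $\QQ$, that contains infinitely
many $V_\nu^M$. We keep only these $\nu$. Then $W$ is irreducible, and any fixed
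polynomial that is nonzero on $W$ vanishes at only $o(|A|^M)$ points of $A^M$.
The last assertion of the proposition is clear from this construction.

\medskip\noindent
{\bf Step 2}: the blow-up.\\
Write a point of $W$ as $x=(x_1,\ldots,x_m)$ with $x_j\in\Aff^{nl}$. Let
$T:=W'\times\PP^{nl+1}\times\PP^m$, with affine coordinates $(u_0,u)$ and
$c=(c_1,\ldots,c_m)$ on the last two factors. On the open set $T^0$ where all
coordinates are finite, the equations
\begin{equation}\label{eq:hash}
     c_j=u_0+u\cdot x_j\qquad(j=1,\ldots,m)
\end{equation}
define a graph. It is smooth of codimension $m$ and transversal to $D'$. Choose a
smooth projective birational model $\tilde T\to T$ that is the blow-up of this
graph over $T^0$, and on which the reduced preimage $\tilde D$ of $D'$ has normal
crossings. Let $E$ be the closure of the exceptional divisor of the blow-up. Then
$K_{\tilde T}+\tilde D$ exceeds the pullback of $K_T+D'$ by an effective divisor
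containing $(m-1)E$.

Suppose that $x\in A^M$, that $c$ is a fixed integer vector, that $u_0$ and the
entries of $u$ are integers of size $O(q)$, and that \eqref{eq:hash} holds modulo
$q$. The corresponding points of $\tilde T$ have $h_E\geq\log q-O(1)$ and ample
height $O(\log H)$. Up to $O(1)$ they have the same ramification term as their
image $P'$ in $W'$. Theorem \ref{thm:vojta} gives
\begin{equation}\label{eq:gain}
   e(P')\geq(m-1)\log q-(nl+2)\log q-\log H-O(1).
\end{equation}
All of this holds outside a proper closed subset. Thus it holds whenever
$\Phi(x,u_0,u,c)\neq 0$, for a fixed integer polynomial $\Phi$ that is nonzero on
$W\times\Aff^{nl+1}\times\Aff^m$. We may assume that $\Phi$ vanishes over
$W\setminus W^0$. For $m$ large, \eqref{eq:gain} implies the desired inequality.

\medskip\noindent
{\bf Step 3}: finding the point.\\
Fix $c\in\ZZ^m$ such that, as a polynomial in $(u_0,u)$, $\Phi$ has a coefficient
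$\phi(x)$ that is nonzero on $W$. By Step 1, $\phi(x)\neq 0$ for at least half of
all $x\in A^M$. For each such $x$, only $O(\log H)$ primes divide the numerator
of $\phi(x)$ or the denominator of a coordinate. By averaging, there is a prime
$p\leq(\log H)^2$ such that at least a quarter of all $x$ are $p$-integral with
$\phi(x)\not\equiv 0\bmod p$. Taking the most frequent residue class, we get a
product set
\[
    B_1\times\cdots\times B_m\subset(A^l)^m
\]
on which $\phi$ has no zero, with $|B_j|\geq|A|^l/(4p^{nM})>mq$.

Choose $(u_0,u)$ uniformly at random modulo $q$. As in universal hashing
\cite{CW}, the events $u_0+u\cdot x_j\equiv c_j$, for $x_j\in B_j$, are pairwise
independent and have probability $1/q$. By Chebyshev's inequality, the
probability that none of them occurs is at most $q/|B_j|<1/m$. Hence for some
$(u_0,u)$ the congruences \eqref{eq:hash} have a solution with $x_j\in B_j$ for
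all $j$. Since $\phi(x)\neq 0$, we can lift $(u_0,u)$ to integers of size $O(q)$
at which $\Phi\neq 0$.
\qed
\end{proof}

\subsection{Twists}

\begin{lemma}\label{lem:fields}
For fixed $d$ and $\eta>0$, the number of fields of degree $d$ that are
unramified outside the primes dividing $N$ is $O(N^{\eta})$.
\end{lemma}

\begin{proof}
We may take $N$ squarefree. The absolute discriminants that occur are $O(N^d)$,
and there are $N^{o(1)}$ of them. If the lemma fails, then for some $\eta>0$ and
a sequence $N\to\infty$, at least $N^\eta$ of the fields have the same absolute
discriminant $\mathfrak d$.

Put $R:=N^{d+1}$. In each field, a box with respect to a reduced integral basis
supplies $\gg R^d\mathfrak d^{-1/2}$ integers whose conjugates are bounded by
$R$. All sides of the box are $\gg N$. So a nonzero polynomial of bounded degree
vanishes on a proportion $O(1/N)$ of it. Let $A\subset\ZZ^d$ be the set of
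characteristic polynomials of the primitive elements in these boxes. Then
$|A|\gg N^\eta R^d\mathfrak d^{-1/2}$, and Proposition \ref{prop:count} applies
with $W=\Aff^{dM}$.

Let $\xi_1,\ldots,\xi_{dM}$ be the roots of the $M$ polynomials. Consider all
linear forms
\[
     y=\sum_{i=1}^{l}\zeta^i\xi_{\sigma(i)},
\]
with $l\leq d$, $\zeta^l=1$ and $\sigma$ injective. For $(W',D')$ take a normal
crossings compactification of the complement of these hyperplanes which dominates
$\PP^{dM}$ and is a cover of $W$. We compute $h_{K_{W'}+D'}(P')$ as the
normalized sum over all places $v$ of $-\log\|\psi(P')\|_v$, where
$\psi=\bigwedge d\xi_i$. If $y_1,\ldots,y_{dM}$ is a basis consisting of such
forms, then $\bigwedge d\log y_i$ is a regular logarithmic form. Hence
$\|\psi\|_v\leq C_v\prod|y_i|_v$, with $C_v=1$ above all but finitely many
primes.

The infinite places contribute at most $dM\log R+O(1)$ to $e(P')$. Apart from a
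fixed finite set, a prime $p\nmid N$ contributes at most $0$. Indeed, it is
unramified, and over $\Aff^{dM}$ the logarithmic form $\psi$ vanishes along $D'$.

Let $p\mid N$ be large. A generator of tame inertia permutes the $\xi_i$. For a
cycle of length $l$, the $l$ corresponding forms $y$ are eigenvectors with
distinct eigenvalues. Their valuations are nonnegative and represent all classes
of $\frac1l\ZZ/\ZZ$, so they add up to at least $(l-1)/2$. The sum of $l-1$ over
all cycles is $M\ord_p\mathfrak d$. Thus $p$ contributes at most
$(1-\frac M2\ord_p\mathfrak d)\log p$. Altogether,
\[
    e(P')\leq M\log(R^d\mathfrak d^{-1/2})+\log N+O(1).
\]
For small $\epsilon$ and large $M$ this contradicts Proposition
\ref{prop:count}.
\qed
\end{proof}

\begin{corollary}\label{cor:twists}
A curve of genus $g$ over $\overline\QQ$ has $O_{g,\eta}(N^\eta)$ models over
$\QQ$ whose Jacobians have good reduction at all $p\nmid N$.
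\end{corollary}

\begin{proof}
Let $Y_0,Y$ be two such models, with Jacobians $J_0,J$. Automorphisms of a curve
act faithfully on the $3$-torsion of its Jacobian. So $Y$ becomes isomorphic to
$Y_0$ over $\QQ(J_0[3],J[3])$. This Galois extension has bounded degree and is
unramified outside $3N$. Each such field splits a bounded number of twists of
$Y_0$.
\qed
\end{proof}

\section{Curves over $\QQ$ with bounded conductor}\label{sec:Q}

\subsection{The upper bounds}

Recall that $f_p\geq 2u+t$, where $u$ and $t$ are the unipotent and toric ranks
of the N\'eron model of the Jacobian, and that $f_p=t$ if $u=0$. By \cite{DM}, a
curve with $f_p\leq 1$ therefore has stable reduction over $\ZZ_p$, of toric rank
$f_p$. In particular, two twists of one curve cannot have exponents $0$ and $1$.

Let $P$ be a point of the coarse moduli space $M_g$ that comes from a curve over
$\QQ$. Let $f_p(P)$ be the minimum of $f_p(Y)$ over all its models $Y/\QQ$, and
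put $N(P):=\prod p^{f_p(P)}$.

\begin{lemma}\label{lem:height}
For a fixed projective embedding of $M_g$ we have $h(P)\ll 1+\log N(P)$.
\end{lemma}

\begin{proof}
Lift $P$ to a point $P'$ of the fine moduli space $A_g(3)$ of principally
polarized abelian varieties with level $3$ structure. Its degree is bounded. At
$p\nmid 3N(P)$ it is integral and its residue field is unramified, as one sees
from a model with $f_p=0$.

Every subvariety of $A_g(3)$ is of log general type (\cite{Zuo}). Given a closed
subvariety, take a resolution and a normal crossings compactification of it. The
ramification term of $P'$ is at most $\log N(P)+O(1)$. So Theorem \ref{thm:vojta}
gives $h(P')\ll 1+\log N(P)$ outside a proper closed subset. Noetherian induction
removes the exceptional set. The lemma follows because the Torelli map is
quasi-finite.
\qed
\end{proof}

Let $\beta$ be as in Case (a) or (b) of Theorem \ref{thm:geo}. In Case (a) we
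count only nonhyperelliptic curves.

\begin{proposition}\label{prop:moduli}
For every $\eta>0$, the number of $P$ with $N(P)\leq X$ is $O(X^{\beta+\eta})$.
\end{proposition}

\begin{proof}
Suppose not. Then for a sequence $X\to\infty$, a fixed affine open subset of
$M_g$ contains a set $A$ of at least $X^{\beta+\eta}$ such points. Embed this
open set as a closed subvariety of $\Aff^n$. By Lemma \ref{lem:height}, we can
apply Proposition \ref{prop:count} with $H$ a fixed power of $X$. We obtain
$W\subset M_g^M$ in which tuples $(P_1,\ldots,P_M)$ of our points are Zariski
dense. On any cover, and outside any proper closed subset, there are arbitrarily
large $X$ and preimages $P'$ of such tuples with
\begin{equation}\label{eq:lower}
    e(P')\geq M(\beta+\eta/2)\log X.
\end{equation}

Resolve the reduced closed substack of $\Mb_g^M$ supported on the closure of $W$.
This gives a smooth stack $\cW$ over $\QQ$ that is projective over $\Mb_g^M$. We
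choose it with a simple normal crossings divisor $D$ whose complement lies over
$W$ and is mapped isomorphically by the resolution. Define $\Delta$ by
\eqref{eq:Delta}. Then $K_\cW+\Delta$ is pseudo-effective by Theorem
\ref{thm:geo}.

The normalization of $\Mb_g$ in the space of curves with level $3$ structure is a
projective scheme. Pulling back its $M$th power and resolving a component, we get
a cover $(W',D')$ of $W$ and a map $\pi:W'\to\cW$. This map is finite \'etale
over $\cW\setminus D$, and $D'=\pi^{-1}(D)_{\rm red}$. The divisor
$K_{W'}+D'-\pi^*(K_\cW+D)$ is effective. Hence, for any $\epsilon>0$ and outside
a proper closed subset,
\begin{equation}\label{eq:pseff}
   h_{K_{W'}+D'}(P')\geq h_{\pi^*(D-\Delta)}(P')-\epsilon\log X-O(1).
\end{equation}
The divisor $D-\Delta=\sum a(t(E))E$ is effective. We bound its height from below
by its local terms at the primes outside a fixed finite set, away from which the
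whole construction spreads out.

\medskip\noindent
{\bf Claim}: For such a prime $p$ let $f:=\sum_jf_p(P_j)$. The contribution of
$p$ to the ramification term of $P'$, minus its contribution to
$h_{\pi^*(D-\Delta)}(P')$, is at most $\beta f\log p$.

If $f\geq 2$ this is clear, since $2\beta\geq 1$. Let $f\leq 1$, and choose
models $Y_j/\QQ$ attaining the minima $f_p(P_j)$. They have stable reduction over
$\ZZ_p$, of total toric rank $f$. They define a $\QQ$-point $y$ of
$\cW\setminus D$, and $P'$ comes from the fiber of $\pi$ over $y$. Since $\cW$ is
projective over $\Mb_g^M$, the point $y$ extends to a $\ZZ_p$-point of $\cW$.

If this point misses $D$, then $P'$ misses $D'$ and its residue field is
unramified at $p$. Both contributions vanish. If it meets a component $E$, the
intersection number is a positive integer, and $t(E)\leq f$ by semicontinuity of
the toric rank. The difference in question is then at most
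$(1-a(t(E)))\log p\leq\beta f\log p$. This proves the claim.

\medskip
Summing over $p$ and using \eqref{eq:pseff}, we find
\[
   e(P')\leq\beta\sum_j\log N(P_j)+\epsilon\log X+O(1)
        \leq(M\beta+\epsilon)\log X+O(1).
\]
This contradicts \eqref{eq:lower}.
\qed
\end{proof}

We can now prove Parts (b) and (c) of Theorem \ref{thm:main}. Let $Y$ be a model
of $P$ with $N_Y\leq X$. Let $n$ be the product of the primes dividing $N_Y$ but
not $N(P)$. At these primes $f_p(Y)\geq 2$, so $N(P)n^2\leq X$. By Corollary
\ref{cor:twists}, each pair $(P,n)$ arises from $O(X^\eta)$ curves. The number of
curves is therefore
\[
   \ll X^\eta\sum_{N(P)\leq X}\big(X/N(P)\big)^{1/2}\ll X^{\beta+2\eta},
\]
by Proposition \ref{prop:moduli}, partial summation, and $\beta\geq 1/2$.

\subsection{The lower bound}

It remains to prove Theorem \ref{thm:main}(a). Consider the equations
\[
   y^2=F(x)=x^{2g+1}+c_2x^{2g-1}+\cdots+c_{2g+1},
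\]
with $c_i\in\ZZ$, $|c_i|\leq T^i$, $\gcd(c_{2g},c_{2g+1})=1$ and $F$ separable.
There are $\gg T^{g(2g+3)}$ of them. Once the Weierstrass point at infinity is
chosen, a curve determines such an equation up to $c_i\mapsto u^{2i}c_i$ with
$u\in\QQ^\times$. By the coprimality condition, each curve occurs at most $2g+2$
times.

For odd $p$, the conductor--discriminant inequality of Obus and Srinivasan
\cite{OS} gives $f_p\leq\ord_p{\rm disc}(F)$. The exponent $f_2$ is bounded in
terms of $g$ (\cite{BK}). Hence the conductor is $O(T^{2g(2g+1)})$. Since
$g(2g+3)/(2g(2g+1))=\alpha_g$, the proof of Theorem \ref{thm:main} is complete.

\medskip
We do not expect $\beta_g$ to be optimal. For $g=3$, the quartics
\[
    y^3=x^4+(c_2x^2+c_5x+c_8)y+c_6x^2+c_9x+c_{12},\qquad |c_i|\leq T^i,
\]
give about $T^{42}$ equations of discriminant $O(T^{72})$. The Picard curves
among them, with $c_2=c_5=c_8=0$, give about $T^{27}$. This suggests the
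following question, which we leave open.

\begin{problem}
Do the numbers of smooth plane quartics and of Picard curves over $\QQ$ with
conductor at most $X$ grow like $X^{7/12}$ and $X^{3/8}$, respectively?
\end{problem}

\begin{thebibliography}{99}

\bibitem{BCHM} Birkar, C., Cascini, P., Hacon, C., McKernan, J.: Existence of
minimal models for varieties of log general type. J. Amer. Math. Soc.
\textbf{23} (2010)

\bibitem{BBW} B\"orner, M., Bouw, I.I., Wewers, S.: Picard curves with small
conductor. arXiv:1701.01986

\bibitem{BKSW} Bouw, I.I., Koutsianas, A., Sijsling, J., Wewers, S.: Conductor
and discriminant of Picard curves. arXiv:1902.09624

\bibitem{BK} Brumer, A., Kramer, K.: The conductor of an abelian variety.
Compositio Math. \textbf{92} (1994)

\bibitem{CP} Campana, F., P\u{a}un, M.: Orbifold generic semi-positivity: an
application to families of canonically polarized manifolds. Ann. Inst. Fourier
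\textbf{65} (2015)

\bibitem{CW} Carter, J.L., Wegman, M.N.: Universal classes of hash functions.
J. Comput. System Sci. \textbf{18} (1979)

\bibitem{Cinkir} Cinkir, Z.: Zhang's conjecture and the effective Bogomolov
conjecture over function fields. Invent. Math. \textbf{183} (2011)

\bibitem{Ell} Counting elliptic curves over $\QQ$ by conductor. Preprint,
arXiv:2612.24983

\bibitem{DM} Deligne, P., Mumford, D.: The irreducibility of the space of curves
of given genus. Publ. Math. IHES \textbf{36} (1969)

\bibitem{Faltings} Faltings, G.: Endlichkeitss\"atze f\"ur abelsche Variet\"aten
\"uber Zahlk\"orpern. Invent. Math. \textbf{73} (1983)

\bibitem{HM} Harris, J., Morrison, I.: Moduli of curves. Springer (1998)

\bibitem{Konno} Konno, K.: Nonhyperelliptic fibrations of small genus and certain
irregular canonical surfaces. Ann. Scuola Norm. Sup. Pisa (4) \textbf{20} (1993)

\bibitem{Langer} Langer, A.: The Bogomolov--Miyaoka--Yau inequality for
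logarithmic surfaces in positive characteristic. Duke Math. J. \textbf{165}
(2016)

\bibitem{Manin} Manin's conjecture for equivariant compactifications of algebraic
groups and homogeneous spaces. Preprint, arXiv:2612.37749

\bibitem{Miyaoka} Miyaoka, Y.: The maximal number of quotient singularities on
surfaces with given numerical invariants. Math. Ann. \textbf{268} (1984)

\bibitem{Mochizuki} Mochizuki, T.: Kobayashi--Hitchin correspondence for tame
harmonic bundles and an application. Ast\'erisque \textbf{309} (2006)

\bibitem{Moriwaki} Moriwaki, A.: Relative Bogomolov's inequality and the cone of
positive divisors on the moduli space of stable curves. J. Amer. Math. Soc.
\textbf{11} (1998)

\bibitem{OS} Obus, A., Srinivasan, P.: Conductor-discriminant inequality for
hyperelliptic curves in odd residue characteristic. Int. Math. Res. Not. (2024)

\bibitem{OAI} OpenAI: Preprint and Lean formalization of Vojta's truncated height
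inequality (2026). Theorem A is cited here through \cite{Manin}, Appendix A, and
arXiv:2612.21913

\bibitem{SSW} Shankar, A.N., Shankar, A., Wang, X.: Large families of elliptic
curves ordered by conductor. Compositio Math. \textbf{157} (2021)

\bibitem{Simpson} Simpson, C.: Constructing variations of Hodge structure using
Yang--Mills theory and applications to uniformization. J. Amer. Math. Soc.
\textbf{1} (1988)

\bibitem{VZ} Viehweg, E., Zuo, K.: Base spaces of non-isotrivial families of
smooth minimal models. In: Complex geometry (G\"ottingen, 2000). Springer (2002)

\bibitem{Vojta} Vojta, P.: A more general $abc$ conjecture. Int. Math. Res. Not.
(1998)

\bibitem{Watkins} Watkins, M.: Some heuristics about elliptic curves. Experiment.
Math. \textbf{17} (2008)

\bibitem{Xiao} Xiao, G.: Fibered algebraic surfaces with low slope. Math. Ann.
\textbf{276} (1987)

\bibitem{Zhang} Zhang, S.: Gross--Schoen cycles and dualising sheaves. Invent.
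Math. \textbf{179} (2010)

\bibitem{Zuo} Zuo, K.: On the negativity of kernels of Kodaira--Spencer maps on
Hodge bundles and applications. Asian J. Math. \textbf{4} (2000)

\end{thebibliography}
\end{document}
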